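\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{condition}{Condition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bM}{\mathbb M_1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bI}{\mathbf I}
\newcommand{\tI}{\tilde{\mathbf I}}
\newcommand{\bW}{\mathbf W}
\newcommand{\En}{\mathcal E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ra}{\rho^{\mathrm a}}
\newcommand{\rp}{\rho^{\mathrm p}}
\title{On large deviations of Coulomb particles with inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}
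\begin{document}
\maketitle

\begin{abstract}
We study $N$ particles in $\R^3$ that obey Newton's law with mean field Coulomb forces and independent white noises in the velocities. The repulsive force is not regularised. For the empirical measure of the trajectories we prove a large deviation upper bound of the Dawson--G\"artner form at every law on path space, and the matching lower bound under a square integrability condition on the force. The particles concentrate exponentially fast around the solution of the Vlasov--Poisson--Fokker--Planck equation on time intervals of any length, and the exact rates are found for deviations of linear statistics in a neighbourhood of their limits. The proof takes a large deviation limit in the equations of motion. This is made possible by a superexponential bound on the singular part of the force, which we derive from Liouville's theorem.
\end{abstract}

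\section{Introduction}
Let $N$ particles in $\R^3$ move according to the equations
\begin{equation}\label{eq:sys}
dX_i=V_i\,dt,\qquad dV_i=\Bigl(\frac1N\sum_{j\ne i}K(X_i-X_j)-\gamma V_i\Bigr)dt+\sigma\,dW_i,\qquad K(x)=\kappa\,\frac{x}{|x|^3}.
\end{equation}
Here $\gamma\ge0$, $\sigma>0$, the $W_i$ are independent standard Wiener processes, $\kappa=1$ for a plasma and $\kappa=-1$ for gravitation. For large $N$, the system is described by the Vlasov--Poisson--Fokker--Planck equation
\begin{equation}\label{eq:vpfp}
\partial_tf+v\cdot\nabla_xf+\mathrm{div}_v\bigl((K*\rho-\gamma v)f\bigr)=\frac{\sigma^2}2\Delta_vf,\qquad \rho=\int f\,dv.
\end{equation}
We ask how small the probability is that the particles behave differently.

For regular kernels the answer is classical, see Tanaka \cite{Tan}, Dawson and G\"artner \cite{DG}, Budhiraja, Dupuis, and Fischer \cite{BDF}, and, for kinetic equations, Duong, Peletier, and Zimmer \cite{DPZ}. The large deviation and exponential concentration results that we know for singular kernels concern first order systems, where the noise acts on the positions, see, e.g., Hoeksema, Holding, Maurelli, and Tse \cite{HHMT}, Chen and Ge \cite{CG}, and Jackson and Zitridis \cite{JZ}. In \eqref{eq:sys} the singularity is in the positions and the noise is in the velocities, so entropy dissipation gives no direct control of the force. Even the law of large numbers in the repulsive case is recent, see Feng and Wang \cite{FW}. To our knowledge, it has been open whether a macroscopic deviation from \eqref{eq:vpfp} is exponentially unlikely and, if it is, at what rate.

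We prove that such deviations are exponentially unlikely. We also prove the upper bound with the expected entropy functional, and show that it is exact at every law that satisfies a square integrability condition on the force. The time interval is arbitrary and no smallness of the interaction is assumed. Most of the results allow the noise to vanish as $N\to\infty$, and they cover gravitation if the force is softened at the scale $N^{-3/2}$.

The plan of the proof is taken from Puhalskii's work on diffusions with two time scales \cite{Puh13}. By exponential tightness, large deviation principles (LDPs) hold along subsequences. Relations that characterise the process are passed to the large deviation limit, and give equations for the unknown rate function. A uniqueness property then identifies that function at regular points, and other points are reached by approximation. Here the relation to be passed to the limit is \eqref{eq:sys} itself. For this, the force has to be controlled outside events of superexponentially small probability, which is the main difficulty. A particle that feels the others but does not act on them has a bounded phase space density, by Liouville's theorem, however singular their field is. We show that, at a cost of at most $e^{N/2}$, the particles can be treated as test particles of this kind until they leave a large ball or take part in a rare local event. A counting argument then bounds the number of rare events.

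Section \ref{sec:main} states the results and compares them with earlier work. Section \ref{sec:gen} collects general tools. The superexponential bound is proved in Section \ref{sec:super} and the limit equations are derived in Section \ref{sec:eq}. Sections \ref{sec:id}--\ref{sec:tilt} identify the rate, and Section \ref{sec:proof} assembles the proofs. Three lemmas on ordinary differential equations are proved in the appendix.

The following notation is used. The time horizon $T$ is fixed, $z=(x,v)\in\R^6$, and $\bC$ is the space of continuous functions $Z=(X,V)$ from $[0,T]$ to $\R^6$. The uniform norm of a path is $\|\cdot\|$ and the $L^p$ norm is $\|\cdot\|_p$. The space $\bM(\mathbb S)$ of probability measures on a Polish space $\mathbb S$ carries a metric for weak convergence, and $B(Q,\delta)$ is an open ball in it. We write $\mu(F)=\int F\,d\mu$, and $\bE_\mu$ for expectation under $\mu$. For a probability $\mu$ and a subprobability $\nu$, we let $H(\mu|\nu)=\int\ln(d\mu/d\nu)\,d\mu$ if $\mu\ll\nu$ and $H(\mu|\nu)=\infty$ otherwise. Wiener measure on paths in $\R^3$ is $\bW$. All LDPs are for rate $N$. Constants $C$ may change from line to line and do not depend on $N$.

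\section{Main results}\label{sec:main}
We allow the force to be softened and the noise intensity to depend on $N$. Fix a smooth radial nonincreasing function $g^1:\R^3\to(0,2]$ that is constant for $|x|\le1/2$ and equals $1/|x|$ for $|x|\ge1$. Let $g^\eps(x)=g^1(x/\eps)/\eps$, $g^0(x)=1/|x|$, and $K^\eps=-\kappa\nabla g^\eps$. Thus $K^0=K$ and, for $\eps>0$,
\begin{equation}\label{eq:K}
K^\eps=K\ \text{ on }\{|x|\ge\eps\},\qquad K^\eps=0\ \text{ on }\{|x|\le\eps/2\},\qquad |K^\eps(x)|\le C(|x|\vee\eps)^{-2}.
\end{equation}
From now on, $Z_i=(X_i,V_i)$ solve \eqref{eq:sys} with $K^{\eps_N}$ and $\sigma_N$ in place of $K$ and $\sigma$.

\begin{condition}\label{con:par}
We have $\sigma_N\to\sigma\in[0,\infty)$. For large $N$, $\sigma_N\ge N^{-1/40}$ and $0\le\eps_N\le N^{-1/3}$. If $\kappa=-1$, then also $\eps_N\ge N^{-3/2}$.
\end{condition}

\begin{condition}\label{con:init}
The $Z_i(0)$ are independent of one another and of the $W_j$. They have a common density $f_0$ such that $f_0(x,v)\le C(1+|v|)^{-4}$ and $\int|v|^2f_0\,dz<\infty$.
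\end{condition}

Both conditions are assumed throughout. The principal case is $\kappa=1$, $\eps_N=0$, $\sigma_N=\sigma>0$. By It\^o's formula, the energy
$\En_t=\frac12\sum_i|V_i|^2+\frac\kappa N\sum_{i<j}g^{\eps_N}(X_i-X_j)$ satisfies
\begin{equation}\label{eq:energy}
d\En_t=\Bigl(\frac32\sigma_N^2N-\gamma\sum_i|V_i|^2\Bigr)dt+\sigma_N\sum_iV_i\cdot dW_i.
\end{equation}
In particular, there are no collisions when $\eps_N=0$, and the system is well posed. We work under
\[
\bP_N=\bP(\,\cdot\mid\En_0\le N^{5/2}).
\]
Since $\bE|\En_0|\le CN$, the conditioning removes an event of probability $O(N^{-3/2})$. The object of study is $L_N=N^{-1}\sum_i\delta_{Z_i}\in\bM(\bC)$.

To define the rate function, we need the motion of one particle in the field of an arbitrary measure. Let $\bD$ be the set of measures $\rho=\rho_t(dx)\,dt$ on $[0,T]\times\R^3$ with $\rho_t(\R^3)\le1$. It is compact and metrisable in the vague topology. We call $\rho$ \emph{bounded} if it has a bounded density. An \emph{input} is a pair $\xi=(z,w)$, where $z=(x,v)\in\R^6$ and $w$ is a continuous path in $\R^3$ with $w_0=0$. The inputs form a Polish space $\Xi$, and the $\xi_i=(Z_i(0),W_i)$ are independent under $\bP$ with law $\Pi=f_0\,dz\otimes\bW$. Let
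\[
G(x)=|x|^{-3}\bigl(\ln(e/|x|)\bigr)^{-3/2}\ind_{\{|x|<1\}},\qquad G(0)=\infty.
\]
This function is integrable and radially nonincreasing. Let $G_\eta(x)$ be its value at radius $|x|\vee\eta$. A \emph{trajectory} on $[0,s]$ for $(\rho,\xi)$ is a continuous function $(X,V)$ such that $\int_0^sG*\rho_t(X_t)\,dt<\infty$ and
\begin{equation}\label{eq:ode}
X_t=x+\int_0^tV_u\,du,\qquad V_t=v+\int_0^t\bigl(K*\rho_u(X_u)-\gamma V_u\bigr)du+\sigma w_t,\qquad t\le s.
\end{equation}
The integral converges because $|K|\le C(1+G)$.

\begin{lemma}\label{le:uniq}
There is at most one trajectory on $[0,s]$. Let $J=J(\rho,\xi)$ be the interval of those $s\in[0,T]$ for which there is one, and let $Z^\rho_t=Z^\rho_t(\xi)$, $t\in J$, denote it. The set $\{(t,\xi):t\in J\}$ and the map $(t,\xi)\mapsto Z^\rho_t(\xi)$ are Borel. If $\rho$ is bounded, then $J=[0,T]$ and $Z^\rho$ is a continuous map from $\Xi$ to $\bC$.
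\end{lemma}

The proof is in the appendix. Let $\Pi^\rho=\Pi(T\in J,\ Z^\rho\in\cdot\,)$, which is a subprobability on $\bC$. For $Q\in\bM(\bC)$, let $\rho[Q]_t$ be the law of $X_t$ under $Q$, and let
\[
\bI(Q)=H\bigl(Q\,|\,\Pi^{\rho[Q]}\bigr).
\]
If $\sigma>0$ and $\rho[Q]$ is bounded, Girsanov's theorem turns this into the usual action. That is the entropy of the initial law relative to $f_0$ plus $(2\sigma^2)^{-1}\bE_Q\int_0^T|u_t|^2dt$, where $u$ is the additional force that acts under $Q$.

\begin{theorem}\label{the:ldp}
\begin{enumerate}
\item For every $Q\in\bM(\bC)$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\ln\bP_N\bigl(L_N\in B(Q,\delta)\bigr)\le-\bI(Q).
\]
\item Suppose that $\sigma_N=\sigma>0$ and
\begin{equation}\label{eq:square}
\bE_Q\int_0^T\bigl(|K|*\rho[Q]_t\bigr)(X_t)^2\,dt<\infty.
\end{equation}
Then
\[
\lim_{\delta\to0}\liminf_{N\to\infty}\frac1N\ln\bP_N\bigl(L_N\in B(Q,\delta)\bigr)=-\bI(Q).
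\]
The same holds for general $\sigma_N$ if $\rho[Q]$ and $dQ/d\Pi^{\rho[Q]}$ are bounded.
\item If $\kappa=1$, then, for every closed set $\mathcal F\subset\bM(\bC)$ and every $b>0$,
\[
\limsup_{N\to\infty}\frac1N\ln\bP_N(L_N\in\mathcal F,\ \En_0\le bN)\le-\inf_{\mathcal F}\bI.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
By the Hardy--Littlewood--Sobolev and H\"older inequalities, \eqref{eq:square} holds whenever $\int_0^T\|\rho[Q]_t\|_{9/5}^3\,dt<\infty$.
\end{remark}

The next two results require that the limit equation have a solution with a bounded spatial density.

\begin{condition}\label{con:sol}
There is a bounded $\bar\rho\in\bD$ such that $\bar\rho_t$ is the law of $X^{\bar\rho}_t$ under $\Pi$.
\end{condition}

We write $\bar Z=Z^{\bar\rho}$. The law of $\bar Z_t$ solves \eqref{eq:vpfp}.

\begin{remark}
The condition does not restrict $T$ in the standard situations. Let $\sigma>0$ and let $f_0$ have a velocity moment of some order greater than $6$. For either sign of $\kappa$, Bouchut \cite{Bou} constructs a global solution of \eqref{eq:vpfp} whose field is bounded on finite time intervals. A bounded field and the decay of $f_0$ give a bounded spatial density, as in \eqref{eq:dens} below. For $\sigma=\gamma=0$ and compactly supported $f_0$ of class $C^1$, see Pfaffelmoser \cite{Pf}.
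\end{remark}

\begin{theorem}\label{the:conc}
Let Condition \ref{con:sol} hold. For every $\alpha>0$ there is $c(\alpha)>0$ such that, for all large $N$,
\[
\bP_N\Bigl(\frac1N\sum_{i=1}^N1\wedge\|Z_i-\bar Z(\xi_i)\|^2\ge\alpha\Bigr)\le e^{-c(\alpha)N}.
\]
One can take $c(\alpha)$ proportional to $\alpha$ if $\sqrt{f_0}$ is of class $C^1$ and
\begin{equation}\label{eq:smooth}
\sqrt{f_0}(z)+|\nabla\sqrt{f_0}(z)|\le C(1+|z|)^{-5}.
\end{equation}
\end{theorem}

\begin{theorem}\label{the:cgf}
Let Condition \ref{con:sol} and \eqref{eq:smooth} hold. Let $S(Z)=\int F(t,Z_t)\,\pi(dt)$, where $\pi\in\bM([0,T])$ and both $F$ and $\nabla_zF$ are bounded and continuous. There is $\theta_0>0$ such that, for $|\theta|<\theta_0$,
\[
\lim_{N\to\infty}\frac1N\ln\bE_{\bP_N}e^{\theta NL_N(S)}=\max_{Q\in\bM(\bC)}\bigl(\theta Q(S)-\bI(Q)\bigr)=:\Psi(\theta),
\]
and $\Psi$ is continuously differentiable. If $\Psi'(0)\le a<\Psi'(\theta_0-)$, then
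\[
\lim_{N\to\infty}\frac1N\ln\bP_N\bigl(L_N(S)\ge a\bigr)=-\sup_{0\le\theta<\theta_0}\bigl(\theta a-\Psi(\theta)\bigr).
\]
\end{theorem}

\begin{remark}
Theorem \ref{the:ldp} falls short of a full LDP. We do not prove the lower bound at laws of finite rate that are not covered by part 2, and the bound for noncompact closed sets is proved only in the setting of part 3. Lower bounds restricted to a class of paths are also what is obtained by Quastel and Yau \cite{QY} for lattice gases and by Bodineau, Gallagher, Saint-Raymond, and Simonella \cite{BGSS} for hard spheres. Heydecker \cite{Hey} shows, for Kac's model, that the expected rate function can be wrong on paths that do not conserve energy. We do not know whether this happens here.
\end{remark}

Earlier work on \eqref{eq:sys} in dimensions above one deals with the mean field limit and with fluctuations on smaller scales. Lazarovici and Pickl \cite{LP}, without noise, and Huang, Liu, and Pickl \cite{HLP}, with noise, truncate the force at distances of about $N^{-1/3}$. Bresch, Jabin, and Soler \cite{BJS} treat the untruncated repulsive force in dimension two for short times, with a partial result in dimension three. The three-dimensional limit is due to Feng and Wang \cite{FW}, see also Jiang and Wu \cite{JW} for Riesz forces. Duerinckx and Jabin \cite{DJ} obtain the limit and the Gaussian fluctuations for the Coulomb force in dimension two, with or without noise. Nam and Nguyen \cite{NN} treat vanishing noise in dimension three for forces less singular than the Coulomb force.

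Several of our tools have known sources. Regarding the solution as a function of the empirical measure of the inputs goes back to Tanaka \cite{Tan}. Superexponential bounds are used to close limit equations by Kipnis, Olla, and Varadhan \cite{KOV}. Girsanov transformations that remove only a part of the interaction appear in Jabir, Talay, and Toma\v sevi\'c \cite{JTT}, for finitely many particles. The flow $Z^\rho$ is a pathwise variant of the Lagrangian flows of Crippa and De Lellis \cite{CDL} and Bohun, Bouchut, and Crippa \cite{BBC}, and the unequal weighting of positions and velocities in Lemma \ref{le:uniq} follows \cite{BBC,LP}. Solutions in which mass escapes to infinite velocity and still generates a field were introduced by Ambrosio, Colombo, and Figalli \cite{ACF}.

\section{Some general tools}\label{sec:gen}
The first assertion below is due to Puhalskii \cite{Puh91}, see also Theorem 3.1 in \cite{Puh13}. The second is Varadhan's lemma, see Dembo and Zeitouni \cite{DZ}.

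\begin{theorem}\label{the:rc}
Let $Y_N$ be an exponentially tight sequence of random elements of a Polish space. Every subsequence has a further subsequence that obeys an LDP with a rate function $\tI$ whose level sets are compact. Along it, $N^{-1}\ln\bE e^{NU(Y_N)}\to\max(U-\tI)$ for all bounded continuous $U$.
\end{theorem}

Such an $\tI$ is called a \emph{large deviation limit point}. By a diagonal argument, the balls about a point $y$ have probabilities at least $e^{-N(\tI(y)+o(1))}$ along the subsequence, provided their radii tend to zero slowly enough.

\begin{lemma}\label{le:gir}
Let $M$ be a continuous local martingale with $M_0=0$ such that $\bP'=e^{M_T-\langle M\rangle_T/2}\,\bP$ is a probability. If $\Gamma\subset\{\langle M\rangle_T\le a\}$ and $q>1$, then $\bP(\Gamma)\le\bP'(\Gamma)^{1/q}e^{a/(2(q-1))}$.
\end{lemma}
\begin{proof}
The process $M'=\langle M\rangle-M$ is a $\bP'$-local martingale and $d\bP/d\bP'=e^{M'_T-\langle M\rangle_T/2}$. Let $q'=q/(q-1)$. On $\Gamma$, the $q'$-th power of this density is at most $e^{q'(q'-1)a/2}e^{q'M'_T-q'^2\langle M\rangle_T/2}$. The last factor has $\bP'$-mean at most one. Apply H\"older's inequality.
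\end{proof}

\begin{lemma}\label{le:reveal}
Let $\xi_1,\dots,\xi_N$ be independent with law $\Pi$, and let them be revealed in rounds $\nu=0,\dots,n$ as follows. In round $\nu$, a set $B_\nu\subset\Xi$ and a function $y_\nu\ge0$ are chosen measurably on the basis of the labels and values revealed in the earlier rounds. All $\xi_i$ in $B_\nu$ are then revealed and receive the weights $y_\nu(\xi_i)$. Suppose that, whatever is revealed, $B_0,\dots,B_n$ partition $\Xi$ and $\sum_\nu\int_{B_\nu}y_\nu\,d\Pi\le\Theta$. Then the expected product of the $N$ weights is at most $\Theta^N$.
\end{lemma}
\begin{proof}
The expectation is the sum, over the ordered partitions $(I_0,\dots,I_n)$ of the labels, of the $\Pi^{\otimes N}$-integrals of $\prod_\nu\prod_{i\in I_\nu}(y_\nu\ind_{B_\nu})(\xi_i)$. Let $b_\nu=\int_{B_\nu}y_\nu\,d\Pi$. Fix the outcome of the rounds before $\nu$, which fixes $b_0,\dots,b_\nu$, and suppose that $j$ labels remain. We claim that the remaining factors, summed over $I_\nu,\dots,I_n$ and integrated, contribute at most $(\Theta-b_0-\dots-b_{\nu-1})^j$. For $\nu=n$ they contribute $b_n^j$. If the claim holds for $\nu+1$, then they contribute at most
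\[
\sum_{i=0}^j\binom ji b_\nu^i(\Theta-b_0-\dots-b_\nu)^{j-i}=(\Theta-b_0-\dots-b_{\nu-1})^j.
\]
The case $\nu=0$ is the assertion.
\end{proof}

Finally, we may and do assume that $\eps_N>0$. Indeed, if $\eps_N=0$, then there are no collisions. Hence there is $\eps_N'\in(0,N^{-1/3}]$ such that all mutual distances exceed $\eps_N'$ on $[0,T]$ outside an event of probability $e^{-N^2}$. Outside that event the systems with $\eps_N$ and $\eps_N'$ coincide, and such an event affects none of our assertions.

\section{A superexponential bound on the singular force}\label{sec:super}
Let $\rho^N_t=N^{-1}\sum_i\delta_{X_i(t)}$ and
\[
\ell=N^{-0.33},\qquad k(x)=|x|^{-2}\ind_{\{\eps_N/2\le|x|\le\ell\}}.
\]
By \eqref{eq:K}, $|K^{\eps_N}-K^\ell|\le Ck$. For a path $Z$, let $\zeta_R(Z)=T\wedge\inf\{t:|Z_t|\ge R\}$. We call particle $i$ \emph{$(R,M)$-regular} if
\[
\int_0^{\zeta_R(Z_i)}G_\ell*\rho_t^N(X_i(t))\,dt\le M\quad\text{and}\quad\int_0^{\zeta_R(Z_i)}k*\rho^N_t(X_i(t))\,dt\le N^{-0.01}.
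\]

\begin{theorem}\label{the:super}
For all $R\ge1$, $\alpha>0$, and $L>0$, there is $M$ such that, for all large $N$,
\[
\bP_N\bigl(\text{at least }\alpha N\text{ particles are not }(R,M)\text{-regular}\bigr)\le e^{-LN}.
\]
\end{theorem}

\begin{proof}
Choose $\lambda$ with $(\alpha/4)\ln\lambda>L+1$. A number $m\ge1$ will be chosen as a large multiple of $\lambda$. Constants $C$ may depend on $R$ but not on $\lambda$ or $m$, constants $C_m$ may also depend on $m$, and $N$ is large.

\emph{Step 1. A bound on the speeds.} Let $A_N=\{\sup_{t\le T}\sum_i|V_i(t)|\le N^{9/5}\}$. Outside $A_N$, the sum $\sum_i|V_i|^2$ reaches $N^{13/5}$. The potential energy is at least $-N^{5/2}$ by Condition \ref{con:par}. Hence, if $\En_0\le N^{5/2}$, then at the first such time the martingale in \eqref{eq:energy} is at least $N^{13/5}/4$, while its quadratic variation is at most $CN^{13/5}$. By the exponential martingale inequality,
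\begin{equation}\label{eq:AN}
\bP_N(A_N^c)\le e^{-N^2}.
\end{equation}

\emph{Step 2. Passive and active particles.} Let
\[
r=N^{-0.51},\quad r'=N^{-0.4},\quad \delta=N^{-1/30},\quad n_1=\lceil mN^{0.01}\rceil,\quad n_2=\lceil N^{0.85}\rceil,
\]
\[
\psi=N^{-0.92}k^2+m^{-1}G_{\eps_N/2}.
\]
Divide $[0,T]$ by a grid $t_\nu=\nu h$, with $h$ so small that $hN^{9/5}\le r$ and $h\sup\psi\le1$. Among the grid times select \emph{trap times}, starting with $0$, with gaps between $r/(2R)$ and $r/R$. Likewise select \emph{recording times} with gaps between $\delta^6/(2R)$ and $\delta^6/R$. The last gaps, up to $T$, may be shorter.

Let $\mathcal B_s$ be the family of closed balls of radius $6s$ with centres in $s\mathbb Z^3\cap\{|x|\le R+1\}$. A \emph{trap} $a$ consists of a trap time, a set $U_a$, and a threshold $n_a$, of one of three types:
\begin{itemize}
\item[(a)] $U_a\in\mathcal B_\ell$ and $n_a=n_1$;
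\item[(b)] $U_a\in\mathcal B_r$ and $n_a=2$;
\item[(c)] $U_a$ is a union of $n_2$ distinct balls from $\mathcal B_{r'}$ and $n_a=2n_2$.
\end{itemize}

We label the particles without altering their motion. Particle $i$ is \emph{passive} before a grid time $\tau_i$, which may be infinite, and is \emph{active} from then on. Write $\rho^N_t=\ra_t+\rp_t$ for the corresponding decomposition. At each grid time $t$, the following rules are applied in turn.
\begin{enumerate}
\item A passive particle with $\sup_{s\le t}|Z_i(s)|\ge R$ becomes active.
\item A passive particle with $\int_0^t\psi*\ra_s(X_i(s))\,ds\ge1$ becomes active.
\item The traps with time $t$ are inspected in a fixed order. If $U_a$ contains at least $n_a$ particles that are still passive, then the trap \emph{fires} and all of them become active.
\end{enumerate}
A particle activated by rule 2 or rule 3 is called \emph{exceptional}. By the choice of $h$,
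\begin{equation}\label{eq:psi}
\int_0^{\tau_i\wedge T}\psi*\ra_t(X_i(t))\,dt\le2\qquad\text{for all }i.
\end{equation}

Suppose that $A_N$ occurs. A particle that is passive at time $t$ was in $\{|x|<R\}$ at the last trap time and has since moved by at most $2r$. At that trap time, no set $U_a$ retained $n_a$ passive particles. The three types of traps therefore give the following for every $t$.
\begin{itemize}
\item[(a)] Each ball of radius $\ell$ contains fewer than $n_1$ passive particles.
\item[(b)] No two passive particles are within distance $r$.
\item[(c)] There are fewer than $n_2$ disjoint pairs of passive particles within distance $r'$.
\end{itemize}
By (a), $\rp_t$ gives mass at most $Cms^3$ to each ball of radius $s\ge\ell$. Integrating over level sets, and using $|K^\ell-K^\delta|\le C(|x|\vee\ell)^{-2}\ind_{\{|x|\le\delta\}}$, we get
\begin{equation}\label{eq:meso}
G_\ell*\rp_t\le Cm,\qquad |K^\ell-K^\delta|*\rp_t\le Cm\delta.
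\end{equation}

Let $e_j(t)=k*\rp_t(X_j(t))$. By (a), this sum has fewer than $n_1$ nonzero terms. Taking a maximal family of pairs in (c) and using (a), we see that at most $2n_1n_2$ passive particles have another one within distance $r'$. Since $(Nr'^2)^{-1}=N^{-0.2}$ and $(Nr^2)^{-1}=N^{0.02}$,
\[
\sum_{j\text{ passive}}e_j(t)^2\le n_1^2\bigl(N^{0.6}+2n_1n_2N^{0.04}\bigr)\le C_mN^{0.92}.
\]
For active $j$, we use $e_j^2\le n_1N^{-2}\sum_{i\text{ passive}}k(X_i-X_j)^2$. By \eqref{eq:psi},
\[
\int_0^T\sum_{j\text{ active}}e_j(t)^2\,dt\le\frac{n_1}N\sum_i\int_0^{\tau_i\wedge T}k^2*\ra_t(X_i(t))\,dt\le2n_1N^{0.92}.
\]
Thus, on $A_N$,
\begin{equation}\label{eq:micro}
\sum_{j=1}^N\int_0^Te_j(t)^2\,dt\le C_mN^{0.93}.
\end{equation}

If particle $i$ is not exceptional, then $\tau_i\ge\zeta_R(Z_i)$. By \eqref{eq:psi} and \eqref{eq:meso}, it satisfies the first requirement of regularity with $M=Cm$. Since $k\le C\ell(\ln(e/\ell))^{3/2}G_{\eps_N/2}$, \eqref{eq:psi} shows that the active particles contribute at most $N^{-0.01}/2$ to the integral in the second requirement. By \eqref{eq:micro}, so do the passive ones, for all but $C_mN^{0.95}$ values of $i$. It remains to bound the probability of
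\[
\Gamma=A_N\cap\{\text{at least }\alpha N/2\text{ particles are exceptional}\}.
\]

\emph{Step 3. Removing the influence of individual passive particles.} At each recording time, after the rules have been applied, count the passive particles in each cube of the lattice $\delta^6\mathbb Z^3$. The array $\mathbf c$ of these counts takes at most $(N+1)^{C\delta^{-24}}=e^{o(N)}$ values. Let $\hat\rho_t$ put the counts from the last recording time, divided by $N$, at the centres of the cubes, and let $E^{\mathbf c}_t=K^\delta*\hat\rho_t$. This field is determined by $\mathbf c$.

Let $p_t$ be the fraction of particles activated since the last recording time. Then $\int_0^Tp_t^2\,dt\le\int_0^Tp_t\,dt\le\delta^6$. On $A_N$, a passive particle has moved by at most $2\delta^6$ since that time. Since $|\nabla K^\delta|\le C\delta^{-3}$,
\[
\|K^\delta*\rp_t-E^{\mathbf c}_t\|_\infty\le C\delta^3+C\delta^{-2}p_t.
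\]
Let $\beta_j(t)=(K^{\eps_N}*\rp_t-E^{\mathbf c}_t)(X_j(t))$. These processes are adapted, and bounded for fixed $N$. The last display, \eqref{eq:meso}, and \eqref{eq:micro} give, on $A_N$,
\[
\sigma_N^{-2}\sum_j\int_0^T|\beta_j|^2dt\le C_mN^{1/20}\bigl(N^{0.93}+N\delta^2\bigr)\le C_mN^{59/60}\le N.
\]
Let $\bP'$ be the Girsanov transform of $\bP$ under which $W_j'=W_j+\sigma_N^{-1}\int\beta_j\,dt$ are independent Wiener processes. By Lemma \ref{le:gir} with $q=2$,
\begin{equation}\label{eq:half}
\bP(\Gamma)\le e^{N/2}\,\bP'(\Gamma)^{1/2}.
\end{equation}
Under $\bP'$, the inputs $\xi_j'=(Z_j(0),W_j')$ are independent with law $\Pi$, and
\begin{equation}\label{eq:aux}
dX_j=V_j\,dt,\qquad dV_j=\bigl(E^{\mathbf c}_t(X_j)+K^{\eps_N}*\ra_t(X_j)-\gamma V_j\bigr)dt+\sigma_N\,dW_j'.
\end{equation}

\emph{Step 4. The frozen system.} Fix a value of $\mathbf c$ and a set $\mathcal T$ of traps. The \emph{frozen system} solves \eqref{eq:aux} with this $\mathbf c$ and with the inputs $\xi_j'$. It uses rules 1 and 2. In rule 3, the traps in $\mathcal T$ fire regardless of their contents and the other traps never fire. By induction over the grid times, the frozen system coincides with the actual one on the event $\Gamma(\mathbf c,\mathcal T)$ that $\Gamma$ occurs, the recorded array is $\mathbf c$, and the set of traps that fire is $\mathcal T$.

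In the frozen system, passive particles have no effect on other particles. Consider first one test particle with input of law $\Pi$. It moves by \eqref{eq:aux} and is subject to the frozen rules, while the paths and activation times of at most $N$ active particles are prescribed deterministically. For fixed $w$, its flow in $\R^6$ has Jacobian $e^{-3\gamma t}$. Hence there is $C_0$, which depends only on $R$, $T$, $\gamma$, and $f_0$, such that
\begin{equation}\label{eq:liou}
\Pi(X_t\in U,\ |V_t|\le R)\le C_0|U|\qquad\text{for Borel }U\subset\R^3,
\end{equation}
where $|U|$ is the volume. Let $\mu_a=n_a/(\lambda C_0N|U_a|)$. We give the particle
\begin{itemize}
\item the weight $\lambda\mu_a$ if it is activated by trap $a$;
\item the weight $\lambda$ if it is activated by rule 2, and before that time the sum of the speeds of the active particles has not exceeded $N^{9/5}$;
\item the weight $1$ otherwise.
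\end{itemize}

We bound the probability of the second case. Only times before the exit from $\{|z|<R\}$ and before the violation of the speed bound matter. Let $r_0=N^{-0.91}$. For each active particle $j$, split the time during which it is active into intervals on which $\int(R+|V_j|)\,dt\le r_0$. In all, at most $CN^{9/5}/r_0$ intervals are needed. If the test particle comes within $r_0$ of particle $j$ during an interval, then it is within $2r_0$ at the start of that interval. By \eqref{eq:liou}, the probability of any such encounter is at most $CN^{9/5}r_0^2=CN^{-0.02}$. In the absence of encounters, $\psi$ in rule 2 can be replaced by $\psi\ind_{\{|x|>r_0\}}$. By \eqref{eq:liou} and Markov's inequality, the second case has probability at most
\[
CN^{-0.02}+C_0T\int_{|x|>r_0}\psi\,dx\le C\bigl(N^{-0.01}+m^{-1}\bigr).
\]
This is at most $1/\lambda$ if $m$ is a large enough multiple of $\lambda$. Applying \eqref{eq:liou} to the traps, we find that the mean weight is at most
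\[
\Theta=2+\frac1N\sum_{a\in\mathcal T}n_a,
\]
whatever the prescribed paths are.

We now apply Lemma \ref{le:reveal} to the frozen system. In round $\nu$ we reveal the whole inputs of the particles activated at $t_\nu$, and in a final round those of the particles that are never activated. The particles activated before $t_\nu$ solve a closed system of equations on $[0,t_\nu]$. Therefore the earlier rounds determine $\ra$ on $[0,t_\nu)$. They also determine the set $B_\nu$ of inputs for which a test particle is activated exactly at $t_\nu$, and its weight on that set. The lemma shows that the product of the $N$ weights has $\bP'$-mean at most $\Theta^N\le2^N\prod_{a\in\mathcal T}e^{n_a}$.

\emph{Step 5. Summing over the traps.} For the three types of traps, respectively,
\[
\frac1{\mu_a}\le\frac{C\lambda}m,\qquad\frac1{\mu_a}\le C\lambda Nr^3,\qquad\frac1{\mu_a}\le C\lambda Nr'^3.
\]
So $\mu_a\ge e^2$ for all $a$ if $m$ is a large enough multiple of $\lambda$. On $\Gamma(\mathbf c,\mathcal T)$, each trap $a\in\mathcal T$ activates at least $n_a$ particles, and the product of the weights is at least $\lambda^{\alpha N/2}\prod_{a\in\mathcal T}\mu_a^{n_a}$. Hence
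\[
\bP'(\Gamma(\mathbf c,\mathcal T))\le2^N\lambda^{-\alpha N/2}\prod_{a\in\mathcal T}(e/\mu_a)^{n_a}.
\]
The sum of the last product over all $\mathcal T$ is at most $\exp\sum_a(e/\mu_a)^{n_a}$. There are at most $C/r$ trap times. The three types contribute to $\sum_a(e/\mu_a)^{n_a}$ at most
\begin{gather*}
Cr^{-1}\ell^{-3}e^{-n_1},\qquad Cr^{-4}(\lambda Nr^3)^2=C\lambda^2N^{0.98},\\
\frac Cr\Bigl(\frac{C}{n_2r'^3}\Bigr)^{n_2}(C\lambda Nr'^3)^{2n_2}\le\frac Cr\bigl(C\lambda^2N^{-0.05}\bigr)^{n_2}.
\end{gather*}
All three are $o(N)$. Summing also over $\mathbf c$, we get $\bP'(\Gamma)\le2^N\lambda^{-\alpha N/2}e^{o(N)}$. By \eqref{eq:half}, $\bP(\Gamma)\le(2e)^{N/2}\lambda^{-\alpha N/4}e^{o(N)}$. Since $\bP_N\le2\bP$, the theorem follows from \eqref{eq:AN} and the choice of $\lambda$.
\end{proof}

\section{The equations for large deviation limit points}\label{sec:eq}
We begin with two properties of the flow $Z^\rho$, which are proved in the appendix.

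\begin{lemma}\label{le:stab}
Let $\rho^n\to\rho$ in $\bD$, $\xi^n\to\xi$, $\sigma_n\to\sigma$, $0\le\ell_n\to0$, and $s_n\in[0,T]$. Let $Z^n\in\bC$ satisfy \eqref{eq:ode} on $[0,s_n]$ with $\rho^n,\xi^n,\sigma_n$, and $K^{\ell_n}$, up to an error in the second equation that tends to zero uniformly. Suppose that $\int_0^{s_n}G_{\ell_n}*\rho^n_t(X^n_t)\,dt\le M$.
\begin{enumerate}
\item If $s_n\to s$, then $s\in J(\rho,\xi)$, $Z^n_{\cdot\wedge s_n}\to Z^\rho_{\cdot\wedge s}$ uniformly, and $\int_0^sG*\rho_t(X^\rho_t)\,dt\le M$.
\item Let $s_n=\zeta_R(Z^n)$. If $t\in J$ and $\sup_{s\le t}|Z^\rho_s|<R$, then $Z^n\to Z^\rho$ uniformly on $[0,t]$. If $T\notin J$, then $\|Z^n\|\ge R$ for large $n$, and $|Z^\rho_s|\ge R$ for some $s\in J$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{le:flow}
Fix $\rho\in\bD$ and $w$. For almost every $z$, either $J=[0,T]$ or $Z^\rho$ is unbounded on $J$. Let $Z^{\rho,\eta}$ solve \eqref{eq:ode} with $K^\eta$ in place of $K$. As $\eta\to0$, $Z^{\rho,\eta}_t\to Z^\rho_t$ locally in measure on $\{z:t\in J\}$. For Borel $\varphi\ge0$,
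\begin{equation}\label{eq:liou2}
\int\ind_{\{t\in J\}}\varphi(Z^\rho_t)\,dz\le e^{3\gamma t}\int\varphi\,dz.
\end{equation}
\end{lemma}

Let $\Lambda^N=N^{-1}\sum_i\delta_{\xi_i}$. Under $\bP_N$, the sequence $(\Lambda^N,\rho^N)$ is exponentially tight in $\bM(\Xi)\times\bD$, because empirical measures of independent identically distributed variables are exponentially tight \cite{DZ} and $\bD$ is compact. From now on, $\tI$ denotes any of its large deviation limit points. We call a pair $(\Lambda,\rho)$ \emph{self-consistent} if
\begin{equation}\label{eq:sc}
\rho_t\ge\Lambda\bigl(t\in J,\ X^\rho_t\in\cdot\,\bigr)\qquad\text{for almost all }t.
\end{equation}
If $\Lambda(T\in J)=1$, then \eqref{eq:sc} is an equality, since $\rho_t$ has mass at most one.

\begin{theorem}\label{the:eq}
For every bounded continuous function $\varphi$ on $\Xi$,
\begin{equation}\label{eq:max}
\max_{(\Lambda,\rho)}\bigl(\Lambda(\varphi)-\ln\Pi(e^\varphi)-\tI(\Lambda,\rho)\bigr)=0.
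\end{equation}
In particular, $\tI(\Lambda,\rho)\ge H(\Lambda|\Pi)$. If $\tI(\Lambda,\rho)<\infty$, then $(\Lambda,\rho)$ is self-consistent.
\end{theorem}

The last assertion is a special case of the next proposition, which also follows the trajectories.

\begin{proposition}\label{pr:lim}
Suppose that events $\Gamma_N$ satisfy $\liminf N^{-1}\ln\bP_N(\Gamma_N)\ge-c>-\infty$ along a subsequence that obeys the LDP with $\tI$. Then there are a further subsequence, outcomes in $\Gamma_N$, and a self-consistent pair $(\Lambda,\rho)$ with $\tI(\Lambda,\rho)\le c$ such that $(\Lambda^N,\rho^N)\to(\Lambda,\rho)$ at these outcomes.

Moreover, one can define on one probability space an input $\xi$ with law $\Lambda$ and pairs $(\xi^N,Z^N)$ whose laws are the measures $N^{-1}\sum_i\delta_{(\xi_i,Z_i)}$ at these outcomes, so that $\xi^N\to\xi$ almost surely and the following hold.
\begin{enumerate}
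\item For each $t$, $\sup_{s\le t}|Z^N_s-Z^\rho_s(\xi)|\to0$ in probability on $\{t\in J(\rho,\xi)\}$.
\item $\|Z^N\|\to\infty$ in probability on $\{T\notin J(\rho,\xi)\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M_n$ be given by Theorem \ref{the:super} for $R=n$, $\alpha=1/n$, and $L=c+1$. The set $\{\tI\le c\}$ is compact, and the infimum of $\tI$ outside any open neighbourhood of it exceeds $c$. By a diagonal argument, we can choose outcomes in $\Gamma_N$ with two properties. First, the distance from $(\Lambda^N,\rho^N)$ to $\{\tI\le c\}$ tends to zero. Second, for each $n$ and all large $N$, fewer than $N/n$ particles fail to be $(n,M_n)$-regular. Pass to a subsequence along which $(\Lambda^N,\rho^N)$ converges to some $(\Lambda,\rho)$, and use Skorokhod's representation to obtain $\xi^N\to\xi$.

Fix $n$ and a point of the new probability space. Along those $N$ for which the sampled particle is $(n,M_n)$-regular, Lemma \ref{le:stab} applies with $R=n$, with the kernel $K^\ell$, and with an error of at most $CN^{-0.01}$. The sampled particle is regular with probability at least $1-1/n$. Letting $n\to\infty$, we get assertions 1 and 2 from part 2 of that lemma.

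Finally, for continuous compactly supported $\varphi\ge0$, assertion 1 and Fatou's lemma give
\[
\int\varphi\,d\rho=\lim_N\int_0^T\bE\,\varphi(t,X^N_t)\,dt\ge\int_0^T\bE_\Lambda[\varphi(t,X^\rho_t);\,t\in J]\,dt.
\]
This is \eqref{eq:sc}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:eq}]
If the inputs are independent with law $e^\varphi\Pi/\Pi(e^\varphi)$, then $|\En_0|$ still has mean $O(N)$. Hence $\bE_{\bP_N}e^{N\Lambda^N(\varphi)}=(1+o(1))\Pi(e^\varphi)^N$, and Theorem \ref{the:rc} gives \eqref{eq:max}. The inequality follows from the variational formula for entropy. For the last assertion, apply Proposition \ref{pr:lim} to slowly shrinking balls about $(\Lambda,\rho)$.
\end{proof}

\section{Identifying the rate at bounded densities}\label{sec:id}
\begin{theorem}\label{the:id}
Let $(\Lambda,\rho^*)$ be self-consistent, with $\rho^*$ and $d\Lambda/d\Pi$ bounded. Then $\rho^*$ is the only $\rho\in\bD$ for which $(\Lambda,\rho)$ is self-consistent, and $\tI(\Lambda,\rho^*)=H(\Lambda|\Pi)$. If $O$ is a neighbourhood of the law of $Z^{\rho^*}$ under $\Lambda$, then
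\begin{equation}\label{eq:low}
\liminf_{N\to\infty}\frac1N\ln\bP_N(L_N\in O)\ge-H(\Lambda|\Pi).
\end{equation}
\end{theorem}

\begin{proof}
Let $\omega(s)=s\ln(e/s)$. We use the standard bounds
\begin{equation}\label{eq:loglip}
|K|*q\le C,\qquad\int|K(x-y)-K(x-y')|\,q(x)\,dx\le C\omega(|y-y'|)\quad\text{for }|y-y'|\le1,
\end{equation}
which hold if $q\ge0$ and $\|q\|_1+\|q\|_\infty\le C$. The second follows by splitting the integral at $|x-y|=2|y-y'|$.

Let $(\Lambda,\rho)$ be self-consistent. Write $Z=Z^\rho$, $Z^*=Z^{\rho^*}$, $E=K*\rho$, $E^*=K*\rho^*$, and
\[
\tau=T\wedge\inf\{t\in J:|Z_t-Z^*_t|\ge1\}.
\]
By Lemma \ref{le:flow}, $\tau\in J$ almost surely. The field $E^*$ is bounded, so $1+|V_t|\le C(1+|V_0|)(1+\|w\|)$ on $\{\tau\ge t\}$. By Condition \ref{con:init} and \eqref{eq:liou2},
\begin{equation}\label{eq:dens}
\Pi\bigl(\tau\ge t,\ Z_t\in dz,\ dw\bigr)\le C(1+\|w\|)^4(1+|v|)^{-4}\,dz\,\bW(dw).
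\end{equation}
Therefore $\Lambda(\tau\ge t,\,X_t\in\cdot\,)$ has a density $q_t\le C$.

Let $d(t)=\bE_\Lambda\sup_{s\le t\wedge\tau}|Z_s-Z^*_s|$, so that $\Lambda(\tau<t)\le d(t)\le1$. For almost all $t$,
\[
\rho_t-\rho^*_t=\bE_\Lambda[\delta_{X_t}-\delta_{X^*_t};\,\tau\ge t]+(\rho_t-q_t\,dx)-\bE_\Lambda[\delta_{X_t^*};\,\tau<t].
\]
The last two measures are nonnegative, by \eqref{eq:sc}, and have mass at most $d(t)$. By \eqref{eq:loglip} and the concavity of $\omega$, $\int|E_t-E^*_t|q_t\,dx\le C\omega(d(t))$. Also, $|E_t^*(X_t)-E_t^*(X^*_t)|\le C\omega(|X_t-X_t^*|)$ on $\{\tau\ge t\}$. Equation \eqref{eq:ode} now gives $d(t)\le C\int_0^t\omega(d(s))\,ds$, and $d=0$ by Osgood's lemma. Thus $\tau=T$ and $Z=Z^*$ almost surely, and $\rho=\rho^*$.

Next, let the maximum in \eqref{eq:max} be attained at $(\Lambda',\rho')$. Then
$\Lambda'(\varphi)-\ln\Pi(e^\varphi)=\tI(\Lambda',\rho')\ge H(\Lambda'|\Pi)$.
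This forces $\Lambda'=e^\varphi\Pi/\Pi(e^\varphi)$ and $\tI(\Lambda',\rho')=H(\Lambda'|\Pi)$. Choose bounded continuous $\varphi_n$ such that $e^{\varphi_n}\to d\Lambda/d\Pi$ boundedly and almost everywhere. By the compactness of $\bD$ and the lower semicontinuity of $\tI$, there is $\rho$ with $\tI(\Lambda,\rho)\le H(\Lambda|\Pi)$. By Theorem \ref{the:eq}, equality holds and $(\Lambda,\rho)$ is self-consistent. Hence $\rho=\rho^*$.

To prove \eqref{eq:low}, take a subsequence that attains the lower limit and obeys an LDP. The events that $(\Lambda^N,\rho^N)$ lies in slowly shrinking balls about $(\Lambda,\rho^*)$ have probabilities at least $e^{-N(H(\Lambda|\Pi)+o(1))}$. Suppose that infinitely often half of this probability were carried by $\{L_N\notin O\}$. Proposition \ref{pr:lim} would then give outcomes with $L_N\notin O$ along which $L_N$ converges to the law of $Z^{\rho^*}$ under $\Lambda$. This is impossible.
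\end{proof}

\section{Approximating laws with square integrable force}\label{sec:appr}
\begin{theorem}\label{the:appr}
Let $\sigma_N=\sigma>0$, let $\bI(Q)<\infty$, and let \eqref{eq:square} hold. Then $\liminf N^{-1}\ln\bP_N(L_N\in O)\ge-\bI(Q)$ for every open set $O$ that contains $Q$.
\end{theorem}
\begin{proof}
Write $\rho=\rho[Q]$. Let $\mathcal A_m$ be the set of paths with $\|Z\|<m$ and $1/m\le dQ/d\Pi^\rho\le m$. Let $Q_m=Q(\,\cdot\mid\mathcal A_m)$ and $\rho^m=\rho[Q_m]$. Then $Q_m\to Q$ and $H_m:=H(Q_m|\Pi^\rho)\to\bI(Q)$. We have $K*\rho^m_t\to K*\rho_t$ wherever $|K|*\rho_t$ is finite, and $Q_m\le2Q$ for large $m$. By \eqref{eq:square} and dominated convergence,
\begin{equation}\label{eq:bm}
\bE_{Q_m}\int_0^T|K*(\rho^m_t-\rho_t)(X_t)|^2dt\to0.
\end{equation}
Fix $\eta>0$, and take $m$ so large that $Q_m\in O$ and the expectation in \eqref{eq:bm} is less than $\eta$. By \eqref{eq:liou2}, $\rho^m_t$ has a density bounded by some $C_m$.

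Let $r=N^{-2/3}$ and $N'=N+\lceil N^{3/4}\rceil$, and sample $N'$ independent paths from $Q_m$. Their speeds are below $m$. Dividing $[0,T]$ into intervals of length $r$, we see that two given paths come within distance $r$ with probability at most $C_mr^2$. The mean number of such pairs is $O(N^{2/3})$. So, with probability tending to one, we can retain $N$ paths whose mutual distances always exceed $r$. Let $\tilde\rho_t$ be the empirical measure of their positions.

For $\delta>0$, let $\tilde k(x)=|x|^{-2}\ind_{\{r\le|x|\le\delta\}}$. At the position of a retained path $i$, for large $N$,
\begin{align*}
|K^{\eps_N}*\tilde\rho_t-K*\rho_t|\le{}&\frac CN\sum_{j\le N'}\tilde k(X_i-X_j)+|K^\delta*(\tilde\rho_t-\rho_t^m)|\\
&+|(K^\delta-K)*\rho^m_t|+|K*(\rho_t^m-\rho_t)|.
\end{align*}
The first term has second moment at most $C_m(\delta^2+(Nr)^{-1})$. The second tends to zero uniformly, in probability, because the empirical measure of the retained paths tends to $Q_m$. The third is at most $C_m\delta$. The fourth is controlled by \eqref{eq:bm} and the law of large numbers. Hence, if $\delta$ is small and $N$ is large, then with probability at least $1/2$ the retained paths satisfy
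\begin{equation}\label{eq:BN}
\begin{gathered}
\sum_i\int_0^T|K^{\eps_N}*\tilde\rho_t-K*\rho_t|^2(X_i(t))\,dt\le5\eta N,\\
\frac1N\sum_i\delta_{Z_i}\in O,\qquad\sum_i\ln\frac{dQ_m}{d\Pi^\rho}(Z_i)\le N(H_m+\eta).
\end{gathered}
\end{equation}
Let $B_N$ be the set of $N$-tuples of paths in $\mathcal A_m$ that satisfy \eqref{eq:BN} and have mutual distances above $r$. We have shown that $\binom{N'}NQ_m^{\otimes N}(B_N)\ge1/2$. Since $\binom{N'}N=e^{o(N)}$,
\[
(\Pi^\rho)^{\otimes N}(B_N)\ge e^{-N(H_m+\eta+o(1))}.
\]

Under $\bP$, consider the independent adapted processes $\tilde Z_i=Z^\rho(\xi_i)$. Let $\tau\le T$ be the first time that some $|\tilde Z_i|$ reaches $m$ or that the first sum in \eqref{eq:BN}, computed for these paths up to the current time, exceeds $5\eta N$. By Lemma \ref{le:flow}, the $\tilde Z_i$ are defined up to $\tau$. Continue them after $\tau$ by the particle dynamics. The resulting process solves the particle equations with an additional drift, whose square integrates to at most $5\eta N$. The Girsanov transform that removes this drift gives it the law of $(Z_1,\dots,Z_N)$ under $\bP$. On $\{(\tilde Z_i)_i\in B_N\}$ we have $\tau=T$. So Lemma \ref{le:gir} gives, for $q>1$,
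\[
(\Pi^\rho)^{\otimes N}(B_N)\le\bP\bigl((Z_i)_i\in B_N\bigr)^{1/q}\exp\frac{5\eta N}{2\sigma^2(q-1)}.
\]
On $B_N$, the initial energy is $O(N^{5/3})$. Therefore
\[
\liminf_{N\to\infty}\frac1N\ln\bP_N(L_N\in O)\ge-q\Bigl(H_m+\eta+\frac{5\eta}{2\sigma^2(q-1)}\Bigr).
\]
Let $m\to\infty$, then $\eta\to0$, and then $q\to1$.
\end{proof}

\section{Regularity of the optimal deviation for small tilts}\label{sec:tilt}
In this section, the hypotheses of Theorem \ref{the:cgf} hold. We show that, for small $\theta$, the variational problem over all self-consistent pairs is solved by a pair to which Theorem \ref{the:id} applies.

\begin{theorem}\label{the:tilt}
There are $\theta_0>0$ and $C$ with the following property. For $|\theta|<\theta_0$, there is a self-consistent pair $(\Lambda^*,\rho^*)$ with $\rho^*$ and $d\Lambda^*/d\Pi$ bounded, which equals $(\Pi,\bar\rho)$ if $\theta=0$. Put $Z^*=Z^{\rho^*}$, $s_\theta=\bE_{\Lambda^*}S(Z^*)$, and $\Psi(\theta)=\theta s_\theta-H(\Lambda^*|\Pi)$. Then every self-consistent $(\Lambda,\rho)$ with $H(\Lambda|\Pi)<\infty$ satisfies
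\begin{gather}
\Lambda(T\notin J)+\bE_\Lambda[1\wedge\|Z^\rho-Z^*\|^2;\,T\in J]\le CH(\Lambda|\Lambda^*),\label{eq:tal}\\
\theta\,\bE_\Lambda[S(Z^\rho);\,T\in J]-H(\Lambda|\Pi)\le\Psi(\theta)-(1-C|\theta|)H(\Lambda|\Lambda^*).\label{eq:cal}
\end{gather}
\end{theorem}

\begin{proof}
\emph{Step 1. Construction of the pair.} The field $\bar E=K*\bar\rho$ is bounded and log-Lipschitz. So its flow, and by \eqref{eq:smooth} also $\bar\rho_t$, are H\"older continuous, uniformly in $t$. It follows that $\nabla\bar E$ is bounded. For constants $A\ge\|\nabla\bar E\|_\infty$, $b$, and $b'$ to be chosen, let $\mathcal D$ be the set of pairs of a vector field $E$ and a function $\Phi$ on $[0,T]\times\R^3$ such that, for almost all $t$,
\[
\|E_t-\bar E_t\|_\infty\le|\theta|b'e^{bt},\qquad\|\nabla E_t\|_\infty\le Ae^{At},\qquad\|\Phi_t\|_{W^{1,\infty}}\le|\theta|be^{b(T-t)}.
\]
This set is nonempty, convex, and weak-$*$ compact in $L^\infty$.

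Given $(E,\Phi)\in\mathcal D$, let $Y_{t,s}(z;w)$ be the flow from time $t$ to time $s$ of \eqref{eq:ode} with the field $E$. Regard $\Phi_s$ as a function of $z$, and define
\begin{gather*}
\phi_t(z;w)=\theta\int_{[t,T]}F(s,Y_{t,s})\,\pi(ds)+\int_t^T\Phi_s(Y_{t,s})\,ds,\qquad
f_t^*=\frac{e^{3\gamma t}}{\Pi(e^{\phi_0})}\,(f_0e^{\phi_0})\circ Y_{t,0},\\
\rho^*_t(x)=\iint f^*_t\,dv\,d\bW,\qquad j_t(x)=\iint f^*_t\,\nabla_v\phi_t\,dv\,d\bW,\\
E'_t=K*\rho^*_t,\qquad\Phi'_t(y)=\int K(x-y)\cdot j_t(x)\,dx.
\end{gather*}
We check that $(E',\Phi')\in\mathcal D$. The number $\theta_0$ is chosen last, so that $|E-\bar E|\le1$ and $\|\phi_0(\cdot\,;w)\|_{W^{1,\infty}}\le1$. By \eqref{eq:smooth},
\begin{equation}\label{eq:fstar}
\sqrt{f_t^*}+e^{-\int_0^t\|\nabla E_s\|_\infty ds}\,\bigl|\nabla\sqrt{f_t^*}\bigr|\le C(1+\|w\|)^5(1+|z|)^{-5},
\end{equation}
where $C$ does not depend on $A$, $b$, or $b'$. We use the classical bound $\|\nabla(K*q)\|_\infty\le C(1+\ln^+\|\nabla q\|_\infty)$, valid for $\|q\|_1+\|q\|_\infty\le C$, see Rein \cite{Rein}. It gives $\|\nabla E'_t\|_\infty\le C(1+\int_0^tAe^{As}ds)=Ce^{At}$. We fix $A\ge C$. From here on, constants may depend on $A$.

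We have $\|\phi_t(\cdot\,;w)\|_{W^{1,\infty}}\le C|\theta|e^{b(T-t)}$. Integration by parts in $v$ shows that
\[
\partial_{x_i}j_t=\iint\bigl(\partial_{x_i}f_t^*\,\nabla_v\phi_t-\partial_{x_i}\phi_t\,\nabla_vf^*_t\bigr)dv\,d\bW.
\]
So $j_t$ and $\nabla j_t$ are bounded by $C|\theta|e^{b(T-t)}$ in $L^1\cap L^\infty$, and $\|\Phi'_t\|_{W^{1,\infty}}\le C|\theta|e^{b(T-t)}$. The backward flows of $E$ and $\bar E$ differ by at most $C\int_0^t\|E_s-\bar E_s\|_\infty ds$. By \eqref{eq:smooth},
\[
\|E'_t-\bar E_t\|_\infty\le C\bigl(\|\rho^*_t-\bar\rho_t\|_1+\|\rho^*_t-\bar\rho_t\|_\infty\bigr)\le C|\theta|\bigl(e^{bT}+b'e^{bt}/b\bigr).
\]
Thus $(E',\Phi')\in\mathcal D$ if $b\ge2C$ and $b'\ge2Ce^{bT}$.

The map $(E,\Phi)\mapsto(E',\Phi')$ is weak-$*$ continuous. Indeed, along a convergent sequence in $\mathcal D$ the flows converge locally uniformly, because the fields are uniformly Lipschitz. Then $\phi_t$ and $f^*_t$ converge pointwise, $j_t$ converges weakly, and $E'$ and $\Phi'$ converge pointwise and boundedly. The Schauder--Tychonoff theorem gives a fixed point $(E^*,\Phi)$. Put $\Lambda^*=e^{\phi_0}\Pi/\Pi(e^{\phi_0})$. Then $(\Lambda^*,\rho^*)$ is self-consistent, and $f^*_t$ is the density of $(Z^*_t,w)$ under $\Lambda^*$ with respect to $dz\,d\bW$. Since $\nabla\rho^*_t$ and $\nabla j_t$ are bounded and integrable, $E^*_t$ and $\Phi_t$ are of class $C^1$.

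\emph{Step 2. Proof of \eqref{eq:tal}.} Let $H=H(\Lambda|\Lambda^*)$, $\chi=d\Lambda/d\Lambda^*$, $Z=Z^\rho$, and $E=K*\rho$. Comparison with $\chi\ln\chi-\chi+1$ gives
\begin{equation}\label{eq:chi}
\Lambda(\chi>2)+\int\bigl(\sqrt\chi\,\ind_{\{\chi\le2\}}-1\bigr)^2d\Lambda^*\le CH.
\end{equation}
Define $\tau$ as in Section \ref{sec:id} on $\{\chi\le2\}$, and let $\tau=0$ on $\{\chi>2\}$. For $t>0$, by \eqref{eq:dens}, the law of $(Z_t,w)$ under $\Lambda$ restricted to $\{\tau\ge t\}$ has a density $\tilde f_t$ with respect to $dz\,d\bW$. Its spatial marginal $q_t$ is at most $C$. Let
\[
p(t)=\Lambda(\tau<t),\qquad h(t)^2=\iint\Bigl(\sqrt{\tilde f_t}-\sqrt{f_t^*}\Bigr)^2dz\,d\bW,\qquad u_t(x)=\iint|\tilde f_t-f^*_t|\,dv\,d\bW.
\]
Then $u_t\le C$ and, by the Cauchy--Schwarz inequality, $\|u_t\|_1+\|u_t\|_2\le Ch(t)$. The measure $\mu_t=\rho_t-q_t\,dx$ is nonnegative and has mass at most $p(t)$. Since $|K|\in L^1+L^2$,
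\begin{equation}\label{eq:split}
|\rho_t-\rho_t^*|\le u_t\,dx+\mu_t,\qquad\bigl\||K|*u_t\bigr\|_2\le Ch(t),\qquad\int(|K|*\mu_t)\,q\,dx\le Cp(t),
\end{equation}
where $q\ge0$ is any function with $\|q\|_1+\|q\|_\infty\le C$.

As $E^*$ is Lipschitz, $\sup_{s\le t\wedge\tau}|Z_s-Z^*_s|\le1\wedge C\int_0^{t\wedge\tau}|E_s-E^*_s|(X_s)\,ds$. By \eqref{eq:split} and the inequality $(1\wedge(y+y'))^2\le2y^2+2y'$,
\begin{equation}\label{eq:d}
d(t):=\bE_\Lambda\sup_{s\le t\wedge\tau}|Z_s-Z^*_s|^2\le C\int_0^t(h^2+p)\,ds,\qquad p(t)\le CH+d(t).
\end{equation}

To bound $h$, let $f^\eta_t$ be the density of $(Z^{\rho,\eta}_t,w)$ under $\Lambda$ restricted to $\{\chi\le2\}$. It is at most $C$. Put $\Delta=\sqrt{f^\eta_t}-\sqrt{f^*_t}$ and $h_\eta(t)^2=\iint\Delta^2dz\,d\bW$. For fixed $w$, after the shift of $v$ by $\sigma w_t$, both square roots solve transport equations with Lipschitz vector fields that preserve the $L^2$ norm. Therefore
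\[
\frac d{dt}h_\eta^2=-2\iint\Delta\,(K^\eta*\rho_t-E_t^*)\cdot\nabla_v\sqrt{f_t^*}\,dz\,d\bW.
\]
By \eqref{eq:fstar}, the function $q=\iint|\Delta|\,|\nabla_v\sqrt{f^*_t}|\,dv\,d\bW$ satisfies $\|q\|_1+\|q\|_\infty\le C$ and $\|q\|_2\le Ch_\eta$. Also, $|K^\eta*\rho_t-E^*_t|\le C|K|*|\rho_t-\rho_t^*|+C\eta$. So \eqref{eq:split} bounds the derivative by $C(hh_\eta+p+\eta)$. By \eqref{eq:chi} and Gronwall's inequality,
\[
h_\eta(t)^2\le C\Bigl(H+\eta+\int_0^t(h^2+p)\,ds\Bigr).
\]
Let $\hat f_t$ be a weak limit point of $f_t^\eta$ in $L^2(dz\,d\bW)$ as $\eta\to0$. The functional $f\mapsto\iint(\sqrt f-\sqrt{f_t^*})^2$ is convex and lower semicontinuous, so it obeys the same bound at $\hat f_t$, with $\eta=0$. By Lemma \ref{le:flow}, $\hat f_t\ge\tilde f_t$. Hence $\iint(\hat f_t^{1/2}-\tilde f_t^{1/2})^2\le\iint(\hat f_t-\tilde f_t)\le p(t)$. With \eqref{eq:d}, this gives $h(t)^2+p(t)\le C(H+\int_0^t(h^2+p)\,ds)$. Consequently,
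\begin{equation}\label{eq:hp}
h^2+p+d\le CH,
\end{equation}
which implies \eqref{eq:tal}.

\emph{Step 3. Proof of \eqref{eq:cal}.} Let $\hat Z$ follow $Z$ until $\tau$ and the flow of $E^*$ afterwards. For a $C^1$ function $\varphi$, the nonlinear variation of constants formula reads
\[
\varphi(\hat Z_s)-\varphi(Z^*_s)=\int_0^{s\wedge\tau}\nabla_v(\varphi\circ Y_{t,s})(Z_t)\cdot(E_t-E^*_t)(X_t)\,dt.
\]
Apply it to $F(s,\cdot)$ and $\Phi_s$, integrate in $s$, and take expectations. With $\tilde j_t=\iint\tilde f_t\nabla_v\phi_t\,dv\,d\bW$, we get
\[
\theta\,\bE_\Lambda S(\hat Z)+\bE_\Lambda\int_0^T\Phi_t(\hat X_t)\,dt=\Lambda(\phi_0)+\int_0^T\!\!\int\tilde j_t\cdot(E_t-E_t^*)\,dx\,dt.
\]
Since $|\tilde j_t-j_t|\le C|\theta|u_t$, \eqref{eq:split} and \eqref{eq:hp} show that replacing $\tilde j$ by $j$ causes an error of at most $C|\theta|H$. By the definition of $\Phi'=\Phi$, the last integral then becomes $\int\Phi\,d(\rho-\rho^*)$. The second term on the left differs from $\int\Phi\,d\rho$ by at most $C|\theta|p(T)$. Hence
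\[
\theta\,\bE_\Lambda S(\hat Z)\le\Lambda(\phi_0)-\int\Phi\,d\rho^*+C|\theta|H.
\]
By the definitions of $\phi_0$ and $\Lambda^*$,
\[
\theta s_\theta=\Lambda^*(\phi_0)-\int\Phi\,d\rho^*,\qquad H(\Lambda|\Pi)=H+H(\Lambda^*|\Pi)+\Lambda(\phi_0)-\Lambda^*(\phi_0).
\]
Since $\hat Z=Z$ outside a set of $\Lambda$-measure $p(T)\le CH$, we obtain \eqref{eq:cal}.
\end{proof}

\section{Proofs of Theorems \ref{the:ldp}--\ref{the:cgf}}\label{sec:proof}
Before each use of Proposition \ref{pr:lim} we pass, by Theorem \ref{the:rc}, to a subsequence that obeys an LDP. By Theorem \ref{the:eq}, the resulting pair satisfies $H(\Lambda|\Pi)\le c$. If $\Lambda(T\in J)=1$, then $L_N$ converges at the chosen outcomes to the law $Q$ of $Z^\rho$ under $\Lambda$, and $\rho=\rho[Q]$. Since entropy decreases under mappings, in this case
\begin{equation}\label{eq:contr}
\bI(Q)\le H(\Lambda|\Pi)\le c.
\end{equation}

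\begin{proof}[Proof of Theorem \ref{the:ldp}]
Suppose that the limit in part 1 equals $-c>-\infty$. There are a subsequence and $\delta_N\to0$ such that Proposition \ref{pr:lim} applies to $\{L_N\in B(Q,\delta_N)\}$. At the chosen outcomes $L_N\to Q$, so the laws of $Z^N$ are tight. By assertion 2 of the proposition, $\Lambda(T\in J)=1$, and \eqref{eq:contr} proves part 1.

Under \eqref{eq:square}, part 2 follows from part 1 and Theorem \ref{the:appr}. In the other case, let $\rho^*=\rho[Q]$ and define $\Lambda$ by $d\Lambda/d\Pi=(dQ/d\Pi^{\rho^*})(Z^{\rho^*})$. Then $(\Lambda,\rho^*)$ is self-consistent and $H(\Lambda|\Pi)=\bI(Q)$, so Theorem \ref{the:id} applies.

Suppose that the upper limit in part 3 equals $-c>-\infty$. Since $\sum_i|V_i|^2\le2\En_t$, \eqref{eq:energy} and the exponential martingale inequality give $b'$ such that $\bP_N(\En_0\le bN,\ \sup_t\En_t>b'N)\le e^{-(c+1)N}$. Apply Proposition \ref{pr:lim} to $\{L_N\in\mathcal F,\ \sup_t\En_t\le b'N\}$. By \eqref{eq:contr}, it suffices to show that $\Lambda(T\in J)=1$.

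By Fatou's lemma, $\bE_\Lambda[|V^\rho_t|^2;\,t\in J]\le2b'$. For $\eta\ge\eps_N$ we have $g^{\eps_N}(x)\ge(|x|\vee\eta)^{-1}$, so \eqref{eq:K} gives
\[
\|K^\eta*\rho^N_t\|_2^2\le C\iint\frac{\rho_t^N(dx)\,\rho_t^N(dy)}{|x-y|\vee\eta}\le C\Bigl(b'+\frac1{\eta N}\Bigr).
\]
Letting $N\to\infty$ and then $\eta\to0$, we find that $K*\rho\in L^2([0,T]\times\R^3)$. Restrict $\Lambda$ to $\{d\Lambda/d\Pi\le m\}$. By \eqref{eq:liou2}, the law of $Z^\rho_t$ on $\{t\in J\}$ then has a density $f_t\le C_m$. Splitting the velocity integral at the optimal radius gives
\[
\int\frac{f_t}{1+|v|}\,dv\le C_m\Bigl(\int|v|^2f_t\,dv\Bigr)^{2/5}.
\]
The left side is thus bounded in $L^1\cap L^{5/2}$, and so in $L^2$. As $m$ is arbitrary,
\[
\int_J\frac{|K*\rho_t(X^\rho_t)|}{1+|V^\rho_t|}\,dt<\infty\qquad\Lambda\text{-almost surely}.
\]
By \eqref{eq:ode}, $\ln(1+|V^\rho_t-\sigma w_t|)$ is then bounded on $J$. So is $Z^\rho$, and $J=[0,T]$ by Lemma \ref{le:flow}.
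\end{proof}

\begin{proof}[Proof of Theorem \ref{the:conc}]
Let $-c$ be the upper limit of $N^{-1}$ times the logarithm of the probability, and suppose that $c<\infty$. Since $\bar Z$ is continuous, Proposition \ref{pr:lim} gives a self-consistent pair with $H(\Lambda|\Pi)\le c$ and
\[
\Lambda(T\notin J)+\bE_\Lambda[1\wedge\|Z^\rho-\bar Z\|^2;\,T\in J]\ge\alpha.
\]
If $c=0$, then $\Lambda=\Pi$ and, by Theorem \ref{the:id}, $\rho=\bar\rho$. The left side would then vanish. So $c>0$. Under \eqref{eq:smooth}, inequality \eqref{eq:tal} with $\theta=0$ gives $\alpha\le Cc$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:cgf}]
Let $\Psi$ and $s_\theta$ be as in Theorem \ref{the:tilt}, and let $\tilde{\mathbf J}$ be a large deviation limit point of the bounded sequence $L_N(S)$. If $\tilde{\mathbf J}(s)<\infty$, apply Proposition \ref{pr:lim} to slowly shrinking intervals about $s$. We get a self-consistent pair such that
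\[
H(\Lambda|\Pi)\le\tilde{\mathbf J}(s),\qquad\bigl|s-\bE_\Lambda[S(Z^\rho);\,T\in J]\bigr|\le C\Lambda(T\notin J).
\]
After decreasing $\theta_0$, we obtain from \eqref{eq:tal} and \eqref{eq:cal} that $\theta s-\tilde{\mathbf J}(s)\le\Psi(\theta)-H(\Lambda|\Lambda^*)/2$. If the left side equals $\Psi(\theta)$, then $\Lambda=\Lambda^*$ and so $s=s_\theta$. On the other hand, $\tilde{\mathbf J}(s_\theta)\le H(\Lambda^*|\Pi)$ by \eqref{eq:low}. Thus $\theta s-\tilde{\mathbf J}(s)$ has the maximum $\Psi(\theta)$, attained only at $s_\theta$. This holds for every limit point, so Theorem \ref{the:rc} gives the convergence to $\Psi(\theta)$. The uniqueness of the maximiser implies that $\Psi$ is continuously differentiable, with $\Psi'(\theta)=s_\theta$.

Let $\bI(Q)<\infty$ and $\rho=\rho[Q]$. The measure $\Lambda$ with $\Pi$-density $\ind_{\{T\in J\}}(dQ/d\Pi^\rho)(Z^\rho)$ makes a self-consistent pair with $\rho$, and $H(\Lambda|\Pi)=\bI(Q)$. By \eqref{eq:cal}, $\theta Q(S)-\bI(Q)\le\Psi(\theta)$. Equality holds for the law of $Z^*$ under $\Lambda^*$, since its rate is at most $H(\Lambda^*|\Pi)$.

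The upper bound on $\bP_N(L_N(S)\ge a)$ is Chebyshev's inequality. For the lower bound, let $\theta_1$ be the largest $\theta\in[0,\theta_0)$ with $s_\theta=a$. For $\theta>\theta_1$ we have $s_\theta>a$, so \eqref{eq:low} gives
\[
\liminf_{N\to\infty}\frac1N\ln\bP_N(L_N(S)\ge a)\ge\Psi(\theta)-\theta s_\theta.
\]
Let $\theta\downarrow\theta_1$.
\end{proof}

\appendix
\section{Appendix}
For $\eta\in(0,1)$, write $l_\eta=\ln(e/\eta)$. We have $s\,l_s^{3/2}\le C\eta\,l_\eta^{3/2}$ for $s\le\eta$. By \eqref{eq:K},
\begin{equation}\label{eq:A1}
|K^\eps-K^\eta|\le C\eta\,l_\eta^{3/2}\,G_\eps\qquad\text{for }0\le\eps\le\eta.
\end{equation}
Moreover,
\begin{equation}\label{eq:A2}
|K(x)-K(y)|\le Cl_\eta^{3/2}(|x-y|+\eta)\bigl(1+G(x)+G(y)\bigr).
\end{equation}
To see this, let $s=|x|\le|y|$. If $s\ge\eta$, then the left side is at most $C|x-y|s^{-3}$, and $s^{-3}\le1+l_\eta^{3/2}G(x)$. If $s<\eta$, then it is at most $2s^{-2}=2s\,l_s^{3/2}G(x)$.

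\begin{proof}[Proof of uniqueness in Lemma \ref{le:uniq}]
For two trajectories on $[0,s]$, let
\[
y_t=l_\eta^{3/4}(|X_t-X'_t|+\eta)+|V_t-V'_t|,\qquad b_t=1+G*\rho_t(X_t)+G*\rho_t(X'_t).
\]
The function $b$ is integrable, and \eqref{eq:A2} gives $\dot y_t\le Cl_\eta^{3/4}b_ty_t$. Hence $y_t\le\eta\,l_\eta^{3/4}\exp(Cl_\eta^{3/4}\int_0^sb_u\,du)$, which tends to zero as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:stab}]
By \eqref{eq:A1}, replacing $K^{\ell_n}$ by $K^\eta$, for $\eta\ge\ell_n$, changes the time integral of the force by at most $CM\eta\,l_\eta^{3/2}$. Since $K^\eta$ is bounded, the paths $Z^n_{\cdot\wedge s_n}$ are uniformly bounded and equicontinuous. Let $Z$ be the limit along a subsequence. If $\varphi$ is continuous and vanishes at infinity, then, for each $t$,
\[
\int_0^{t\wedge s_n}\varphi*\rho^n_u(X^n_u)\,du\to\int_0^{t\wedge s}\varphi*\rho_u(X_u)\,du.
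\]
Here we use that the time marginals of the $\rho^n$ are dominated by Lebesgue measure. The function $G$ is an increasing limit of nonnegative continuous functions of compact support, and each of them is at most $G_{\ell_n}$ for large $n$. So $\int_0^sG*\rho_u(X_u)\,du\le M$. Taking $\varphi=K^\eta$, using \eqref{eq:A1} again, and letting $\eta\to0$, we see that $Z$ satisfies \eqref{eq:ode} on $[0,s]$. Part 1 follows by uniqueness.

For part 2, apply part 1 along subsequences on which $s_n$ converges, and note that $|Z^n_{s_n}|\ge R$ whenever $s_n<T$. In the first case, $s_n<t$ infinitely often would give $|Z^\rho_s|\ge R$ for some $s\le t$. So $s_n\ge t$ eventually, and the convergence follows. In the second case, no subsequence of $s_n$ tends to $T$, which gives both assertions.
\end{proof}

\begin{proof}[End of the proof of Lemma \ref{le:uniq}]
By part 1 of Lemma \ref{le:stab} with $\ell_n=0$, the set of $(t,\xi)$ such that $t\in J$ and $\int_0^tG*\rho_u(X^\rho_u)\,du\le M$ is closed, and $Z^\rho_{\cdot\wedge t}(\xi)$ is continuous on it. This gives measurability. If $\rho$ is bounded, then so is $G*\rho$. The same lemma, applied to $Z^{\rho,\eta}$ with $s_n=T$, shows that $T\in J$, and continuity follows.
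\end{proof}

\begin{proof}[Proof of Lemma \ref{le:flow}]
The map $z\mapsto Z_t^{\rho,\eta}$ is a diffeomorphism with Jacobian $e^{-3\gamma t}$. Let
$a_\eta(z)=\int_0^{\zeta_R(Z^{\rho,\eta})}G*\rho_t(X_t^{\rho,\eta})\,dt$. Then $\int a_\eta\,dz\le CR^3\|G\|_1$. By Fatou's lemma, for almost every $z$, $a_\eta(z)$ is bounded along some sequence $\eta\to0$. Since $G_\eta\le G$, part 2 of Lemma \ref{le:stab}, applied for every integer $R$, gives the first assertion.

By the same lemma, $\ind_{\{a_\eta\le M\}}|Z^{\rho,\eta}_t-Z^\rho_t|\to0$ at every $z$ with $t\in J$ and $\sup_{s\le t}|Z^\rho_s|<R$. The set $\{a_\eta>M\}$ has measure at most $CR^3/M$. This gives the convergence in measure. Finally, Fatou's lemma gives \eqref{eq:liou2} for continuous $\varphi\ge0$, and hence for Borel $\varphi\ge0$.
\end{proof}

\end{document}
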